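# The Exact Range of Solvability in a Dirichlet Problem of Lawson and Osserman

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\eta$ be a Hopf map between spheres. Lawson and Osserman showed that the Dirichlet problem for the minimal surface system with boundary values $R\eta$ has no solution for large $R$, and that a cone solves it for one value $R_0$. We determine the whole range of solvability for the Hopf map $S^{15}\to S^8$. A solution exists if and only if $R\le R_0=\sqrt{17/28}$, and it is then unique, up to multiplicity, among all stationary varifolds with the given boundary. For $R>R_0$, non-existence persists under uniformly small changes of the data. No symmetry, stability or gradient bound is assumed. The proof rests on a comparison principle for minimal submanifolds of arbitrary codimension.

## 1 Introduction

In codimension one, the Dirichlet problem for minimal graphs over a ball has exactly one solution for all continuous data [6]. Lawson and Osserman [8] discovered that existence, uniqueness and regularity all fail in higher codimension.

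Their main examples are the multiples $R\eta$ of the three Hopf maps $S^3\to S^2$, $S^7\to S^4$ and $S^{15}\to S^8$. The problem is solvable for small $R$ and unsolvable for large $R$. The map $R_0|x|\eta(x/|x|)$ is a singular solution, where $R_0=\sqrt5/2$, $\sqrt3/2$ and $\sqrt{17/28}$, respectively. They were led to this cone by the expectation that a singular solution should appear where solvability ends; see the survey [18].

Whether solvability really ends there has remained unclear. Wang [13] proved existence for general data under an explicit smallness condition, and Ding, Jost and Xin [3] treated mean convex domains. Ding and Yuan [4] found equivariant analytic solutions for every $R<R_0$. The non-existence results of [8] and [17] require $R$ to be large. Analysis of the equivariant ordinary differential equation cannot close the gap, since a solution need not inherit the symmetry of its boundary values. Moreover, for certain other maps between spheres, Xu, Yang and Zhang [16] found solutions beyond the slope of the cone, and infinitely many at that slope.

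We settle the question for the octonionic Hopf map. Let $B$ be the open unit ball. A *solution* with boundary values $\phi$ is a map, continuous on $\overline B$ and locally Lipschitz in $B$, that equals $\phi$ on $\partial B$ and whose graph over $B$ is stationary. More generally, an $n$-varifold *spans* a compact set $\Gamma$ if it is defined and stationary in the complement of $\Gamma$ and has bounded support.

**Theorem A.** *Let $\eta:S^{15}\to S^8\subset\mathbb R^9$ be the Hopf map and let $R_0=\sqrt{17/28}$.*

*(a) If $0\le R\le R_0$, there is exactly one solution with boundary values $R\eta$. It is analytic for $R<R_0$ and is the Lawson–Osserman cone for $R=R_0$. Every $16$-varifold spanning the graph of $R\eta$ is a constant multiple of the graph of this solution.*

*(b) If $R>R_0$, there is $\epsilon>0$ such that no continuous $\phi$ with $\sup|\phi-R\eta|<\epsilon$ admits a solution. In fact, the support of every $16$-varifold spanning the graph of $\phi$ misses $\mathbb R^{16}\times\{0\}$.*

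The existence statement in (a) is due to [8] and [4]. What is new is the uniqueness and part (b). To my knowledge, the exact range of solvability was not previously known for any homotopically nontrivial map $S^{n-1}\to S^{m-1}$ with $n>m$. The differential of the cone has eight singular values equal to $2R_0>1$, so uniqueness theorems based on small singular values, such as [9], do not apply.

Applying (a) to an area-minimizing current shows that all these solutions minimize area. For the cone this was proved in [15]. For $R<R_0$ it shows that the Ding–Yuan graph over $\mathbb R^{16}$, which is entire, analytic, non-affine and of bounded slope, is area-minimizing.

The proof compares an arbitrary stationary varifold with a fixed minimal submanifold $M$. Each barrier is a round sphere from which a thin funnel runs out to infinity along $M$. These barriers play the role that the Hardt–Simon foliation [5] plays for hypersurfaces. Their profile is modelled on Lawlor's curvature criterion for cones [7]. The use of the distance function as a barrier in higher codimension follows Ambrosio–Soner [1] and Tsai–Wang [12].

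The comparison needs the dimension to be large relative to the curvature of $M$, and I have not been able to make it work for the other two Hopf maps. For those, Theorem 4.1 gives only a partial result. In the case $S^3\to S^2$ it lowers the non-existence bound $R\ge4.2$ quoted in [13] to $R>\sqrt3$.

Section 2 recalls the maximum principle and constructs the comparison submanifolds. The comparison principle is proved in §3 and Theorem A in §4. The appendix contains the curvature computations.

## 2 Preliminaries

We write $X=(x,y)\in\mathbb R^n\times\mathbb R^m$, and $\operatorname{tr}_T$ for the trace over an $n$-plane $T$. The following maximum principle is standard; see [1], [14].

**Lemma 2.1** *Let $V$ be an $n$-varifold that is stationary near $X_0\in\operatorname{spt}V$. Suppose $u$ is $C^2$ near $X_0$ and $u|_{\operatorname{spt}V}$ has a local maximum at $X_0$. Then $\operatorname{tr}_TD^2u(X_0)\le0$ for some $n$-plane $T$ orthogonal to $\nabla u(X_0)$.*

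*Proof.* Suppose not. For large $\lambda$, the function $\tilde u=e^{\lambda u}-|X-X_0|^4$ then satisfies $\operatorname{tr}_TD^2\tilde u>0$ near $X_0$ for all $n$-planes $T$. It also has a strict local maximum on $\operatorname{spt}V$ at $X_0$. For small $\epsilon$, the vector field $(\tilde u-\tilde u(X_0)+\epsilon)_+^2\nabla\tilde u$, localized near $X_0$, gives a positive first variation. This contradicts stationarity. □

For the rest of this section $n=16$ and $m=9$. We look for minimal graphs of the form $f(x)=p(r)\eta(x/r)$, where $r=|x|$. Put

$$t=\frac pr,\qquad s=p',\qquad L=1+4t^2,\qquad q=\frac{rp''}{1+s^2}.$$

By the computation (5.3) below, the graph is minimal exactly when

$$q+7s+\frac{8(s-4t)}{L}=0. \tag{2.1}$$

With a dot denoting $d/d\log r$, this becomes

$$\dot t=s-t,\qquad \dot s=(1+s^2)q,\qquad q=\Big(7+\frac8L\Big)\big(s_*(t)-s\big),\qquad s_*(t)=\frac{32t}{15+28t^2}. \tag{2.2}$$

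The equilibrium $(0,0)$ gives the plane, and $(R_0,R_0)$ gives the cone. We need two more orbits. The first is that of [4], and we include its construction in order to obtain explicit bounds.

**Proposition 2.1** *System (2.2) has the following solutions.*

*(I) A solution on $0<r<\infty$ along which $t$ increases from $0$ to $R_0$, with*
$$t\le s\le\min\{\tfrac{32}{15}t,\ 0.79\},\qquad |q|\le0.6 .$$
*The corresponding map $f$ extends analytically to $\mathbb R^{16}$.*

*(II) For any $r_1>0$, a solution on $r_1\le r<\infty$ along which $t$ decreases from $3/2$ to $R_0$, with*
$$\tfrac8{13}\le s\le s_*(t)<R_0,\qquad 0\le q\le0.21 .$$

*Proof.* We have
$$s_*'=\frac{32(15-28t^2)}{(15+28t^2)^2}\ge-\frac4{15},\qquad \max s_*=\frac{16}{\sqrt{420}}<0.79 .$$
On the line $s+t=2R_0$, therefore, $(s_*-s)/(t-R_0)\ge11/15$, while $\dot t=-2(t-R_0)$. So on this line $\dot s+\dot t$ has the sign of $t-R_0$. We shall also use the equation for $g=s_*(t)-s$:
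$$\dot g=s_*'(t)(s-t)-(1+s^2)(7+8/L)\,g. \tag{2.3}$$

(I) The origin is a saddle with eigenvalues $1$ and $-17$, and its unstable direction is $s=2t$. Take the unstable orbit with $t>0$. Since $s_*(t)>t$ for $0<t<R_0$, this orbit stays in the triangle $0<t<s<2R_0-t$. Thus $t$ increases and the orbit converges to $(R_0,R_0)$. It cannot cross $s=0.79$ or $s=32t/15$, because $\dot s<0$ there. Hence
$$|s_*'(t)(s-t)|\le\frac{544\,t}{(15+28t^2)^2}<0.58 .$$
The function $0.6/(7+8/L)$ increases along the orbit, and $g\to0$ as $r\to0$. By (2.3), $|g|$ never reaches this function, so $|q|\le 0.6$.

Near $r=0$ both $t$ and $s$ are $O(r)$. Therefore $f$ is a $C^1$ weak solution on $\mathbb R^{16}$, and it is analytic by Morrey's theorem [10].

(II) Start at $(t,s)=(3/2,\,8/13)$, where $g=0$. For $t>R_0$ we have $s_*'<0$ and $s_*<R_0$, so $\dot g>0$ wherever $g=0$. The orbit therefore stays in the region
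$$t>R_0,\qquad 2R_0-t<s\le s_*(t).$$
There $s$ increases and $\dot t\le R_0-t$, so $t$ decreases to $R_0$. By (2.3),
$$\dot g\le\tfrac4{15}\cdot\tfrac{23}{26}-7.8\,\big(1+\tfrac{64}{169}\big)g ,$$
which gives $g\le0.022$. Since $7+8/L\le28/3$, we obtain $q\le0.21$. □

## 3 A distance estimate

In this section $n\ge16$ and the codimension is arbitrary. Let $M$ be a closed subset of $\mathbb R^{n+m}$ which, away from the origin, is a smooth embedded $n$-dimensional minimal submanifold, possibly with boundary. If $\partial M\neq\emptyset$, we assume that $\partial M$ lies in a sphere $\{|Y|=\rho_1\}$ and that $|Y|\ge\rho_1$ on $M$. Otherwise we put $\rho_1=0$.

Let $A^\nu$ be the second fundamental form in the direction of a unit normal $\nu$. We write $|A^\nu|$ for its Hilbert–Schmidt norm and $\|A^\nu\|$ for its operator norm. Call $M$ *admissible* if the following scale invariant conditions hold away from the origin. Here $\perp$ denotes projection to the normal space at $Y$.

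1. $|Y^\perp|\le0.42\,|Y|$.
2. $|Y|^2|A^\nu|^2\le13$ and $|Y|\,\|A^\nu\|\le9/8$ for every unit normal $\nu$ at $Y$.
3. If $Y,\tilde Y\in M$ and $|\tilde Y-Y|\le0.43\min\{|Y|,|\tilde Y|\}$, then, after possibly interchanging the two points,
$$|(\tilde Y-Y)^\perp|\le\frac94\,\frac{|\tilde Y-Y|^2}{|Y|}.$$

To define the barrier, let $\delta_0=(1+\pi)/22<0.19$ and
$$v(\delta)=\begin{cases}11\delta,&0\le\delta\le\frac1{22},\\[2pt] \frac12+\tan(11\delta-\frac12),&\frac1{22}\le\delta<\delta_0.\end{cases}$$
Then
$$v'=11\big(1+(v-\tfrac12)_+^2\big),\qquad v\ge11\delta. \tag{3.1}$$
Set $G(\delta)=\exp\big(-\int_\delta^{\delta_0}v^{-1}\big)$ for $\delta\le\delta_0$, and $G=1$ for $\delta\ge\delta_0$. This function is continuous and nondecreasing, and it vanishes only at $0$. Direct integration gives
$$G(\tfrac1{22})=\exp\Big(-\frac{\pi+4\log2}{55}\Big)>\frac89 . \tag{3.2}$$
With $d=\operatorname{dist}(\cdot,M)$, define the continuous function
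$$F(X)=|X|\,G\big(d(X)/|X|\big),\qquad F(0)=0 .$$
Its zero set is $M\cup\{0\}$.

**Theorem 3.1** *Let $M$ be admissible and let the $n$-varifold $V$ span $\Gamma$. Then*
$$F\le\max\Big\{\sup_\Gamma F,\ \tfrac{10}9\rho_1\Big\}\quad\text{on }\operatorname{spt}V .$$

*Proof.* Suppose not. The maximum of $F$ on the compact set $\operatorname{spt}V\cup\Gamma$ is then attained at a point $X\notin\Gamma$ with $d(X)>0$ and $|X|>\frac{10}9\rho_1$. Rescale so that $|X|=1$. Write $\rho$ for the distance to the origin and $\delta=d/\rho$. We shall contradict Lemma 2.1, applied to $\log F$.

If $\delta(X)>\delta_0$, then $\log F=\log\rho$ near $X$, and $\operatorname{tr}_TD^2\log\rho=n>0$ for all $T\perp X$. So we may assume $0<\delta\le\delta_0$ at $X$.

We first show that $d$ is smooth near $X$. Let $Y$ be a point of $M$ nearest to $X$. Then $Y\neq0$ and $(X-Y)\cdot Y\le\delta|Y^\perp|$. This holds also when $Y\in\partial M$, since there the tangential part of $Y$ is a nonnegative multiple of the conormal pointing into $M$. By condition 1,
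$$1\le|Y|^2+0.84\,\delta|Y|+\delta^2 .$$
Together with the triangle inequality this gives $0.9<|Y|<1.19$. As $\rho_1<0.9$, the point $Y$ is interior, and $\nu=(X-Y)/\delta$ is a unit normal.

A second nearest point $\tilde Y$ would satisfy $|\tilde Y-Y|\le0.38$ and
$$\nu\cdot(\tilde Y-Y)=\frac{|\tilde Y-Y|^2}{2\delta}>\frac52\,|\tilde Y-Y|^2 .$$
The same would hold with the two points interchanged, contrary to condition 3. So $Y$ is unique. The eigenvalues $k_i$ of $A^\nu$ satisfy $|k_i|\le5/4$, hence $\delta|k_i|<1/4$. Thus $X$ is not a focal point, and $d$ is smooth near $X$.

The Hessian $D^2d$ has eigenvalues $\mu_i=-k_i/(1-\delta k_i)$ on $T_YM$, eigenvalue $0$ on $\nu$, and eigenvalue $1/\delta$ on the remaining normal directions. Since $|\mu_i|\le5/3<1/\delta$, the $\mu_i$ are the $n$ smallest eigenvalues of $D^2d+\frac53\nu\otimes\nu$. By minimality and condition 2,
$$\sum\mu_i=-\delta\sum\frac{k_i^2}{1-\delta k_i}\ge-\frac43\cdot\frac{13}{0.81}\,\delta\ge-22\,\delta .$$
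Consequently, for every $n$-plane $T$,
$$\operatorname{tr}_TD^2d\ge-22\,\delta-\tfrac53|\nu^T|^2, \tag{3.3}$$
where $\nu^T$ is the projection of $\nu$ to $T$.

Suppose now that $\delta<\delta_0$, and put $h=1/v$. At $X$ we have
$$\nabla\log F=X+h\nabla\delta=h\big(\nu+(v-\delta)X\big),$$
$$D^2\log F=(1-\delta h)D^2\rho+hD^2d-d\rho^2-2h\,d\rho\,d\delta+h'\,d\delta^2. \tag{3.4}$$
Let $T$ be an $n$-plane orthogonal to $\nabla\log F$, and put $w=|X^T|^2$. On $T$ we have $h\,d\delta=-d\rho$. Also $\nu^T=-(v-\delta)X^T$, so $|\nu^T|^2\le v^2w$. Using $\operatorname{tr}_TD^2\rho=n-w$ and (3.3), we obtain
$$\begin{aligned}\operatorname{tr}_TD^2\log F&=n-(n-w)\frac\delta v+\frac1v\operatorname{tr}_TD^2d-v'w\\&\ge n-(n+22)\frac\delta v-\frac53\,vw-v'w .\end{aligned} \tag{3.5}$$

It remains to bound $w$. Put $\gamma=\nu\cdot X=\nu\cdot Y+\delta$. By condition 1, $|\nu\cdot Y|\le0.42\cdot1.19<\frac12$, and so $|\gamma|<1$. Because $T$ is orthogonal to $\nu+(v-\delta)X$,
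$$w\le\frac{1-\gamma^2}{1-\gamma^2+(v-\delta+\gamma)^2}\le\frac1{1+(v+\nu\cdot Y)^2}\le\frac1{1+(v-\frac12)_+^2}.$$
It follows that $vw\le(1+\sqrt5)/4<0.81$. By (3.1), also $v'w\le11$ and $\delta/v\le1/11$. Now (3.5) gives
$$\operatorname{tr}_TD^2\log F\ge\frac{10n-22}{11}-12.35>0,$$
since $n\ge16$. This contradicts Lemma 2.1.

Finally suppose $\delta=\delta_0$. The formula for $h$ continues analytically across $\delta_0$, with $h(\delta_0)=0$ and $h'(\delta_0)=-11$. The corresponding continuation of $G$ is at most $1$ near $\delta_0$. It defines a smooth function $\tilde F\le F$ near $X$ with $\tilde F(X)=F(X)$, so $\tilde F$ also has a local maximum on $\operatorname{spt}V$ at $X$. Its gradient there is parallel to $X$. For $T\perp X$, formula (3.4) gives
$$\operatorname{tr}_TD^2\log\tilde F=n-11|\nu^T|^2>0,$$
again a contradiction. □

The next statement is proved in the appendix.

**Proposition 3.1** *The Lawson–Osserman cone in $\mathbb R^{25}$ and the graphs given by orbits (I) and (II) are admissible.*

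## 4 Proof of Theorem A

*Proof.* There are four steps.

**1.** Let $0\le R\le R_0$. Take $M$ to be the plane if $R=0$ and the cone if $R=R_0$. Otherwise take the entire graph (I), dilated so that $p(1)=R$. Then $M$ is admissible, has no boundary, and contains the origin and the graph $\Gamma$ of $R\eta$. Its part over $\overline B$ is a solution.

Let $V$ span $\Gamma$. Theorem 3.1 gives $F=0$ on $\operatorname{spt}V$, so $\operatorname{spt}V\subset M$. Since $\operatorname{tr}_TD^2|x|^2\ge2(n-m)>0$ for every $T$, Lemma 2.1 gives $|x|\le1$ on $\operatorname{spt}V$. The origin carries no mass, by the monotonicity formula. The constancy theorem [11, §41], applied to the connected manifold $M\cap\{0<|x|<1\}$, shows that $V$ is a constant multiple of the graph over $B$. This proves (a).

**2.** For (b) we need a second barrier. It is of the type used for the Simons cone in [2]. Put $\beta=(n-m)/(m-1)=7/8$ and
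$$\Psi(x,y)=|x|^4-\beta^2|y|^4 .$$
At a point where $\Psi>0$, let $\sigma=\beta|y|^2/|x|^2\in[0,1)$. The restriction of $D^2\Psi/(4|x|^2)$ to $(\nabla\Psi)^\perp$ has eigenvalues
$$1\ \ (n-1\text{ times}),\qquad-\beta\sigma\ \ (m-1\text{ times}),\qquad-\frac{3\beta\sigma(1-\sigma^2)}{1+\beta\sigma^3}.$$
The sum of the $n$ smallest is
$$\beta(1-\sigma)\Big(m-1-\frac{3\sigma(1+\sigma)}{1+\beta\sigma^3}\Big)>0 . \tag{4.1}$$

Suppose $V$ spans a compact set on which $\Psi<0$. By Lemma 2.1 and (4.1), $\Psi\le0$ on $\operatorname{spt}V$. So the support can meet $\{y=0\}$ only at the origin. The same reasoning applies to $\Psi(x-x_0,y)$ for small $x_0\neq0$, and it excludes the origin too. Hence $\operatorname{spt}V$ misses $\{y=0\}$.

If $R>\sqrt{8/7}$ and $\epsilon$ is small, this applies directly to every varifold spanning the graph of $\phi$.

**3.** Let $R_0<R\le\sqrt{8/7}$. Take $M$ to be the graph (II), with $r_1$ chosen so that $p(1)=R$. Then $\rho_1=\frac{\sqrt{13}}2r_1$. Put $\rho_2=\frac54\rho_1$. Let $\theta(X)=\arctan(|y|/|x|)$ be the angle between $X$ and $\mathbb R^{16}\times\{0\}$.

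Along $M$ we have $p\ge\frac32r_1+\frac8{13}(r-r_1)$. If $r\ge1.55\,r_1$, this gives $|Y|>2.4\,r_1>\frac{23}{22}\rho_2$. Therefore, for $Y\in M$,
$$|Y|\le\tfrac{23}{22}\rho_2\quad\Longrightarrow\quad t\ge\frac8{13}+\frac{23}{26\cdot1.55}>1.186\quad\Longrightarrow\quad\theta(Y)>49.8^\circ. \tag{4.2}$$
In particular, the graph of $R\eta$ lies outside the closed ball of radius $\rho_2$. It also lies in $M$, where $F=0$. Choose $\epsilon$ so small that $|X|>\rho_2$ and $F\le\rho_1$ on the graph of $\phi$.

Let $V$ span the graph of $\phi$, and let $X\in\operatorname{spt}V$ with $|X|\ge\rho_2$. Theorem 3.1 gives $G(d(X)/|X|)\le8/9$. By (3.2), there is $Y\in M$ with $|X-Y|<|X|/22$. Hence
$$\theta(X)\ge\theta(Y)-\arcsin\tfrac1{22}>\theta(Y)-2.7^\circ .$$
Since $\theta>\arctan R_0>37^\circ$ on $M$, no such $X$ lies in $\{y=0\}$.

If $|X|=\rho_2$, then (4.2) applies to $Y$. It gives $\theta(X)>47^\circ>\arctan\sqrt{8/7}$, that is, $\Psi(X)<0$. So the restriction of $V$ to $\{|X|<\rho_2\}$ spans the compact set $\operatorname{spt}V\cap\{|X|=\rho_2\}$, on which $\Psi<0$. By step 2, its support also misses $\{y=0\}$.

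**4.** We have shown that for every $R>R_0$ and small $\epsilon$, the support of any varifold spanning the graph of $\phi$ misses $\{y=0\}$. A solution would therefore extend $\phi$ to a continuous map $\overline B\to\mathbb R^9\setminus\{0\}$. For $\epsilon<R$ the map $\phi/|\phi|$ is homotopic to $\eta$, which is not null-homotopic. So no solution exists, and (b) is proved. □

Steps 2 and 4 give a partial result for the other two Hopf maps.

**Theorem 4.1** *There is no solution with boundary values $R\eta$ if $\eta$ is the Hopf map $S^3\to S^2$ and $R>\sqrt3$, or if $\eta$ is the Hopf map $S^7\to S^4$ and $R>2/\sqrt3$.*

*Proof.* For $(n,m)=(8,5)$ we have $\beta=3/4$. Inequality (4.1) still holds, because
$$4+3\sigma^3-3\sigma(1+\sigma)=1+3(1-\sigma)(1-\sigma^2)>0 .$$
So steps 2 and 4 apply.

For $(n,m)=(4,3)$, choose $b$ with $R^{-2}<b<1/3$. The function $|x|^2-b|y|^2$ is negative on the boundary. Its Hessian has trace at least $2(1-3b)>0$ on every $4$-plane. By Lemma 2.1 it is negative on the graph of any solution. So the solution has no zero, which is impossible as in step 4. □

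The ranges $\sqrt5/2<R\le\sqrt3$ and $\sqrt3/2<R\le2/\sqrt3$, respectively, are left open.

## 5 Appendix

We derive (2.1) and prove Proposition 3.1.

The Hopf map is given by $\eta(\omega)\cdot e=\langle P_e\omega,\omega\rangle$. Here $e\mapsto P_e$ is a linear map from $\mathbb R^9$ to the symmetric $16\times16$ matrices, with $P_e^2=|e|^2I$. Fix $\omega\in S^{15}$ and write $\eta=\eta(\omega)$. The $(\pm1)$-eigenspaces $E_\pm$ of $P_\eta$ have dimension $8$, and $\omega\in E_+$. For a unit vector $e\perp\eta$, the matrix $P_e$ interchanges $E_+$ and $E_-$. The map $e\mapsto P_e\omega$ is an isometry from $\eta^\perp$ onto $E_-$. Hence $d\eta$ vanishes on $E_+\cap\omega^\perp$ and doubles lengths on $E_-$.

Consider two points $Y=(r\omega,p\eta)$ and $\tilde Y=(\tilde r\tilde\omega,\tilde p\tilde\eta)$ of the graph, and let $\Delta=\tilde\omega-\omega$. Then
$$D^2:=|\tilde Y-Y|^2=(\tilde r-r)^2+(\tilde p-p)^2+r\tilde r|\Delta|^2+p\tilde p\,|\tilde\eta-\eta|^2 .$$
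At $Y$, put $c=(1+s^2)^{-1/2}$ and
$$N=c\,(-s\omega,\ \eta),\qquad Q_e=L^{-1/2}(-2tP_e\omega,\ e)\quad(e\perp\eta,\ |e|=1).$$
Direct calculation gives
$$N\cdot(\tilde Y-Y)=c\Big(\tilde p-p-s(\tilde r-r)+\frac{s\tilde r}2|\Delta|^2-\frac{\tilde p}2|\tilde\eta-\eta|^2\Big), \tag{5.1}$$
$$Q_e\cdot(\tilde Y-Y)=L^{-1/2}\Big(2(\tilde p-t\tilde r)\langle P_e\omega,\Delta\rangle+\tilde p\,\langle P_e\Delta,\Delta\rangle\Big). \tag{5.2}$$
Both expressions vanish to second order at $\tilde Y=Y$. So $N$ and the $Q_e$ are normal, and every unit normal has the form $\nu=\cos\alpha\,N+\sin\alpha\,Q_e$.

The tangent vector lying over $\xi\omega+a+b$, with $a\in E_+\cap\omega^\perp$ and $b\in E_-$, has squared length $(1+s^2)\xi^2+|a|^2+L|b|^2$. The second order terms of (5.1) and (5.2) give
$$\begin{aligned}A^N&=\frac cr\Big((1+s^2)q\,\xi^2+s|a|^2+(s-4t)|b|^2\Big),\\ A^{Q_e}&=\frac4{r\sqrt L}\big\langle P_e\big((s-t)\xi\omega+ta\big),\,b\big\rangle .\end{aligned} \tag{5.3}$$
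The second form is traceless, and the vanishing of the trace of the first is (2.1).

On a minimal graph, $rA^N/c$ therefore has eigenvalues $q$, $s$ and $-(7s+q)/8$, with multiplicities $1$, $7$ and $8$. The eigenvalues of $rA^{Q_e}$ are $\pm2t/L$, each seven times, and $\pm2c(s-t)/L$. The two forms are orthogonal to each other, so
$$|A^\nu|^2\le\max\{|A^N|^2,|A^{Q_e}|^2\},\qquad\|A^\nu\|^2\le\|A^N\|^2+\|A^{Q_e}\|^2. \tag{5.4}$$

We now check the three conditions. The cone satisfies all the inequalities stated for orbit (I), and we treat it with that case. Recall that $|Y|=r\sqrt{1+t^2}$.

*Condition 1.* We have $|Y^\perp|/|Y|=|\sin(\arctan t-\arctan s)|$. In case (I), the tangent of this angle is at most $17t/(15+32t^2)<0.39$. In case (II), the angle is largest at $(t,s)=(\frac32,\frac8{13})$, where its sine is $23/\sqrt{3029}<0.42$.

*Condition 2.* We use the inequality $2t\sqrt{1+t^2}/L\le1/\sqrt3$, which is equivalent to $(2t^2-1)^2\ge0$.

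In case (I), $c\sqrt{1+t^2}\le1$ and $|s-t|\le\frac{17}{15}t$. Hence $|Y|\|A^N\|\le0.79$ and $|Y|\|A^{Q_e}\|\le0.66$. The condition follows from (5.4), since $16\cdot0.79^2<13$ and $0.79^2+0.66^2<(9/8)^2$.

In case (II), $st\le ts_*(t)\le12/13$ and $s^2\le17/28$. So $s^2t^2+0.09s^2\le0.91$, which means $c^2s^2(1+t^2)\le0.91$. Also $cq\sqrt{1+t^2}\le0.33$. Therefore $|Y|^2\|A^N\|^2\le0.91$ and
$$|Y|^2|A^N|^2\le0.33^2+7\cdot0.91+\tfrac18\big(7\sqrt{0.91}+0.33\big)^2<13 .$$
Since $|s-t|\le t$, we have $|Y|^2\|A^{Q_e}\|^2\le1/3$ and $|Y|^2|A^{Q_e}|^2\le16/3$. The condition follows from (5.4), since $0.91+\frac13<(9/8)^2$.

*Condition 3.* Order the points so that $\tilde r\le r$ in case (I) and $\tilde r\ge r$ in case (II). In both cases $\tilde p\le t\tilde r$. By the mean value theorem, $\tilde p-t\tilde r=(\bar s-t)(\tilde r-r)$, where $\bar s$ is an intermediate value of $s$. Also $2|\tilde r-r||\Delta|\le D^2/\sqrt{r\tilde r}$. Thus (5.2) gives
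$$|Q_e\cdot(\tilde Y-Y)|\le\frac{|\bar s-t|\sqrt{r/\tilde r}+t}{\sqrt L}\cdot\frac{D^2}r . \tag{5.5}$$

In case (I), $|Y|\le1.27r$, so $\tilde r\ge r-0.43|Y|\ge0.45r$. Moreover $|\bar s-t|\le\frac{17}{15}t$ and $t/\sqrt L\le0.421$. So the right side of (5.5) is at most $1.14D^2/r$.

For (5.1), the bound $(1+s^2)|q|\le1$ gives $|\tilde p-p-s(\tilde r-r)|\le1.12(\tilde r-r)^2/r$. The last two terms of (5.1) have opposite signs, and the first of them is at most $0.4\,\tilde r|\Delta|^2$. If $t\le\frac12$, the second has modulus at most $\tilde r|\Delta|^2$, because $|\tilde\eta-\eta|\le2|\Delta|$. If $t\ge\frac12$, its modulus is at most $p\tilde p|\tilde\eta-\eta|^2/r$. In either case $|N\cdot(\tilde Y-Y)|\le1.12D^2/r$. Altogether
$$|Y|\,|(\tilde Y-Y)^\perp|\le1.27\sqrt{1.12^2+1.14^2}\,D^2<\tfrac94D^2 .$$

In case (II), $|\bar s-t|\le t$ and $t/\sqrt L\le\frac12$, so the right side of (5.5) is at most $D^2/r$. Here $(1+s^2)q\le0.34$ and $s<R_0<t$, so (5.1) gives
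$$r\,|N\cdot(\tilde Y-Y)|\le0.17(\tilde r-r)^2+0.4\,r\tilde r|\Delta|^2+0.65\,p\tilde p\,|\tilde\eta-\eta|^2\le0.65D^2 .$$
Since $|Y|\le1.81r$, we conclude that
$$|Y|\,|(\tilde Y-Y)^\perp|\le1.81\sqrt{1+0.65^2}\,D^2<\tfrac94D^2 .$$
This proves Proposition 3.1. □
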